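\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1}\ }{\hfill$\Box$\bigskip}

\begin{document}

\title{The number of triangles in graphs of given order and booksize}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n/6\leq b<n/4$. We prove that a nonbipartite graph with $n$ vertices, at
least $\lfloor n^{2}/4\rfloor$ edges, and no edge in more than $b$ triangles
has at least $b^{2}(n-4b)$ triangles, and that the extremal graph is unique.
This was conjectured by Conlon, Fox and Sudakov.

The result follows from a sharp inequality between a cubic form and the minimum
of a quadratic form. The same inequality determines Gromov's cofilling profile
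$\varphi_{2}$ on $[0,2/9]$.\bigskip

\textbf{Keywords: }\textit{books; number of triangles; multilinear forms;
maximum cut; cofilling profile.}
\end{abstract}

\section*{Introduction}

We write $e(G)$ and $k_{3}(G)$ for the numbers of edges and triangles of a
graph $G$. The \emph{booksize} $bk(G)$ is the largest number of triangles on
one edge.

How few triangles can a graph with $n$ vertices and more than $n^{2}/4$ edges
have if its booksize is at most $b$? Rademacher showed that such a graph has at
least $\lfloor n/2\rfloor$ triangles, see \cite{Erd62}. Edwards, and
independently Khad\v{z}iivanov and Nikiforov, proved that its booksize exceeds
$n/6$, see \cite{BoNi05} and \cite{KhNi79}. Mubayi \cite{Mub12} asked for the
tradeoff between these results, and found that the number of triangles becomes
cubic once $b/n$ drops below $1/4$.

Conlon, Fox and Sudakov \cite{CFS20} conjectured the exact answer for
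$n/6\leq b<n/4$. As far as we know, their conjecture has been confirmed only
near the two ends of this interval. Here we prove it for all $n$ and $b$,
together with the case of equality. As a by-product we settle the case $d=2$ of
a conjecture of Matou\v{s}ek and Wagner \cite{MaWa14} on cofilling profiles.

Our perturbation step is in the spirit of Nikiforov's work \cite{Nik11} on the number of cliques.
One writes the counts as multilinear forms and tests a constrained minimum
against explicit perturbations. Expanding the forms then turns each
perturbation into an inequality between their partial derivatives. In our
problem the minimum is taken over sign vectors, so the Lagrange multipliers of
\cite{Nik11} are not available. Our proof rests on a fractional cover built
from the first derivatives.

\section{Main results}

Let $G$ be a graph on $[n]=\{1,\ldots,n\}$. For $\mathbf{s}\in\{-1,1\}^{n}$ set
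\[
R(\mathbf{s})=\sum_{ij\in E(G)}(1+s_{i}s_{j}),\qquad
\tau(G)=\frac{1}{2}\min_{\mathbf{s}}R(\mathbf{s}).
\]
Thus $\tau(G)$ is the least number of edges whose removal makes $G$ bipartite.

Given an integer $b$ with $n/6\leq b<n/4$, define the graph $S_{b,n}$ as
follows. Take disjoint independent sets $U_{1},U_{2},U_{3},W_{1},W_{2},W_{3}$
with
\[
|U_{1}|=|U_{2}|=|W_{1}|=|W_{2}|=b,\quad
|U_{3}|=\lceil(n-4b)/2\rceil,\quad|W_{3}|=\lfloor(n-4b)/2\rfloor.
\]
Join completely $U_{i}$ to $U_{j}$ and $W_{i}$ to $W_{j}$ for $i\neq j$, and
$U_{i}$ to $W_{i}$ for every $i$. So $S_{b,n}$ is a blow-up of the triangular
prism.

Our central result does not mention books.

\begin{theorem}
\label{mainTh}Let $b$ be a real number with $n/6\leq b<n/4$; if $n$ is odd,
suppose that $(n+1)/6\leq b\leq(n-1)/4$. If $G$ is a graph of order $n$ with
$e(G)\geq\lfloor n^{2}/4\rfloor$ and $\tau(G)\geq b(n-4b)$, then
\[
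k_{3}(G)\geq b^{2}(n-4b).
\]
When $b$ is an integer, equality holds only for $G=S_{b,n}$.
\end{theorem}

\subsection{Books and triangles}

Every triangle loses an edge when $G$ is made bipartite, and so
\begin{equation}
k_{3}(G)\leq bk(G)\,\tau(G). \label{book}
\end{equation}
In Section \ref{app} we combine (\ref{book}) with Theorem \ref{mainTh} to prove
the conjecture of Conlon, Fox and Sudakov.

\begin{theorem}
\label{thCFS}Let $b$ be an integer with $n/6\leq b<n/4$. Let $G$ be a graph of
order $n$, other than the balanced complete bipartite graph, with
$e(G)\geq\lfloor n^{2}/4\rfloor$ and $bk(G)\leq b$. Then
$k_{3}(G)\geq b^{2}(n-4b)$, with equality if and only if $G=S_{b,n}$.
\end{theorem}

\subsection{The cofilling profile}

To \emph{switch} a graph at a vertex set $X$ is to interchange edges and
nonedges between $X$ and its complement. A graph is \emph{minimal} if no
switching decreases its size. A triple of vertices is \emph{odd} if it spans
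one or three edges. The number $N(H)$ of odd triples of $H$ is invariant under
switching; see \cite{Sei76} for these notions. Gromov's cofilling profile
\cite{Gro10}, \cite{MaWa14} is
\[
\varphi_{2}(\alpha)=\liminf_{n\rightarrow\infty}\min\left\{
N(H)\Big/\binom{n}{3}:H\text{ is minimal of order }n,\ e(H)\geq\alpha
\binom{n}{2}\right\}.
\]

\begin{theorem}
\label{thCof}Let $n/3\leq x<n/2$. If $H$ is a minimal graph of order $n$ with
$e(H)\geq x(n-2x)$, then $N(H)\geq x^{2}(n-2x)$. Moreover,
\[
\varphi_{2}(\alpha)=\frac{3}{4}\alpha\left(1+\sqrt{1-4\alpha}\right)
\quad\text{for }0\leq\alpha\leq2/9.
\]
\end{theorem}

Let $c_{3}$ be the largest constant such that, for any $n$ points in general
position in $\mathbb{R}^{3}$, some point of the space lies in at least
$(c_{3}-o(1))\binom{n}{4}$ of the tetrahedra that they span. Gromov's theorem,
as presented in \cite{MaWa14}, gives
$c_{3}\geq\varphi_{3}(\frac{1}{2}\varphi_{2}(\frac{1}{3}\varphi_{1}(\frac{1}{4})))$,
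where the neighboring profiles satisfy $\varphi_{1}(\alpha)=2\alpha(1-\alpha)$
and $\varphi_{3}(\alpha)\geq\alpha$. Hence $c_{3}\geq\varphi_{2}(1/8)/2$, and
we obtain

\begin{corollary}
$c_{3}\geq\frac{3}{64}\left(1+1/\sqrt{2}\right)>0.0800$.
\end{corollary}

\subsubsection*{Known previous results}

Conlon, Fox and Sudakov \cite{CFS20} introduced $S_{b,n}$ and proved Theorem
\ref{thCFS} for $b=n/6$ and for $0.2495n\leq b<n/4$. Recently Chen, Ma and Wang
\cite{CMW26} treated the values of $b$ close to $n/6$.

Averaging over the cuts given by neighborhoods is a device that goes back to
\cite{EFPS88}. It yields $k_{3}(G)\geq n\tau(G)/6$ whenever $e(G)\geq n^{2}/4$,
see \cite{Sud07}. This contains the inequality of Theorem \ref{mainTh} for
$b=n/6$, and our proof starts from the same cuts.

The upper bound on $\varphi_{2}$ in Theorem \ref{thCof} is due to Matou\v{s}ek
and Wagner \cite{MaWa14}. They gave a similar bound for every profile
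$\varphi_{d}$ and conjectured that it is tight; we do not address $d\geq3$.
They also showed that $\varphi_{2}(\alpha)\geq\frac{3}{2}\alpha-O(\alpha^{2})$.
Kr\'{a}l', Mach and Sereni \cite{KMS12} proved that
$\varphi_{2}(\alpha)\geq\frac{9}{7}\alpha(1-\alpha)$ for $\alpha\leq2/9$ and
that $c_{3}>0.0748$.

\section{Proof of Theorem \ref{mainTh}}

We first dispose of a numerical inequality, needed only in Claim \ref{cl5}.

\begin{lemma}
\label{le1}Let $0<z<x$, $n=2x+z$, $p=x-z$, $0<\delta<1$, and
$h_{0}=\sqrt{z^{2}+4\delta xp}$. Suppose that $h_{0}\leq h\leq n$ and
$g\geq\sqrt{2zh+z^{2}+h_{0}^{2}}-z$, and set
\[
\rho=g-\frac{\delta}{1+\delta}\cdot\frac{2n+h+g}{4}.
\]
If $z\leq n/8$, then $\rho>(1+\delta)z$. If $z>n/8$, then $\rho>\min(z,p)$.
\end{lemma}

\begin{proof}
By homogeneity let $n=1$. Then $4xp=(1-z)(1-3z)$, $g\geq h_{0}$, and
\[
4(1+\delta)\rho=(4+3\delta)g-\delta(2+h).
\]

Let $z\leq1/8$. As $h\leq1$, it is enough to show that
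\[
(4+3\delta)h_{0}>3\delta+4z(1+\delta)^{2}=(4+3\delta)z+\delta(3+5z+4z\delta).
\]
Since $3+5z+4z\delta\leq33/8$, this follows from $h_{0}>z+\delta k$, where
$k=33/(8(4+3\delta))$. After squaring, the last inequality reads
$2zk+\delta k^{2}<(1-z)(1-3z)$. It holds because $9\delta^{2}-15\delta+8>0$,
and so
\[
2zk+\delta k^{2}\leq\frac{k}{4}+\delta k^{2}
=\frac{33}{64}\cdot\frac{8+39\delta}{(4+3\delta)^{2}}<\frac{35}{64}
\leq(1-z)(1-3z).
\]

Now let $z>1/8$ and $\mu=\min(z,p)$. It suffices to prove that
\begin{equation}
\sqrt{2zh+z^{2}+h_{0}^{2}}-z>\frac{4\mu(1+\delta)+\delta(2+h)}{4+3\delta}.
\label{aim}
\end{equation}
The left side is concave in $h$ and the right side is linear, so we need only
check $h=h_{0}$ and $h=1$.

For $h=h_{0}$ write $h_{0}=z+2j$. Then $0<j<p$ and $\delta xp=j(j+z)$, and
(\ref{aim}) is equivalent to
\[
(z+2j-\mu)xp>j(j+z)(x+\mu-j).
\]
We have $(j+z)(x+\mu-j)\leq x^{2}-(p-j)^{2}<x^{2}$. Also,
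\[
(z+2j-\mu)p-jx=(z-\mu)p+j(p-z)\geq0
\]
both for $\mu=z\leq p$ and for $\mu=p\leq z$. This settles the case $h=h_{0}$.

For $h=1$ both sides of (\ref{aim}) are concave functions of $\delta\in[0,1]$.
Replacing the right side by its tangent at $\delta=1$, and comparing at
$\delta=0$ and $\delta=1$, we are left with
\[
\sqrt{2z+2z^{2}}-z>\frac{52\mu+9}{49}\qquad\text{and}\qquad
\sqrt{1-2z+5z^{2}}>z+\frac{8\mu+3}{7}.
\]
In the first inequality the left side increases with $z$ and exceeds $2/5$ at
$z=1/8$, while the right side is below $2/5$, as $\mu\leq1/5$. In the second
the left side is at least $\sqrt{4/5}$, while the right side is at most $6/7$,
as $7z+8\mu\leq\min(15z,4-5z)\leq3$.
\end{proof}

\subsection*{The forms and their derivatives}

Let $G$ and $b$ satisfy the hypotheses of Theorem \ref{mainTh}. Set
\[
x=2b,\qquad z=n-4b,\qquad p=x-z,\qquad\theta=n^{2}/4-\lfloor n^{2}/4\rfloor.
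\]
Thus $n=2x+z$, $z>0$, and $p\geq0$. If $n$ is odd, then $z\geq1$ and $p\geq1$.
We know that $R(\mathbf{s})\geq xz$ for all $\mathbf{s}$, and we have to show
that $4k_{3}(G)\geq x^{2}z$.

Let $a_{ij}=-1$ if $ij\in E(G)$, and $a_{ij}=1$ otherwise, also when $i=j$.
Consider the cubic multilinear form
\[
L(\mathbf{w})=\sum_{i<j<k}\frac{1-a_{ij}a_{jk}a_{ki}}{2}\,w_{i}w_{j}w_{k},
\]
and write $N$, $D_{u}$, $D_{uv}$ for the values of $L$,
$\partial L/\partial w_{u}$, $\partial^{2}L/\partial w_{u}\partial w_{v}$ at
$(1,\ldots,1)$. They count, respectively, all odd triples, those containing
$u$, and those containing $u$ and $v$. In particular, $D_{uv}=|A_{uv}|$, where
\[
A_{uv}=\{t:a_{uv}a_{vt}a_{tu}=-1\}.
\]
If $\{u,v,w\}$ is odd, then every vertex lies in an odd number of the sets
$A_{uv}$, $A_{vw}$, $A_{wu}$. Hence
\begin{equation}
D_{uv}+D_{vw}+D_{wu}\geq n. \label{sum}
\end{equation}

For a sign vector $\mathbf{s}$, let $G_{\mathbf{s}}$ be the switching of $G$
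whose edges are the pairs $ij$ with $s_{i}s_{j}a_{ij}=-1$, and set
$\gamma(\mathbf{s})=\frac{1}{2}\sum_{i}s_{i}$. Suppose that $I$ edges lie inside
the two classes defined by $\mathbf{s}$, and that $M$ edges are missing between
them. Then $e(G_{\mathbf{s}})=I+M$ and $e(G)=n^{2}/4-\gamma(\mathbf{s})^{2}-M+I$,
and so
\begin{equation}
R(\mathbf{s})=2I=e(G_{\mathbf{s}})+\gamma(\mathbf{s})^{2}+e(G)-n^{2}/4.
\label{Rs}
\end{equation}

Write $G_{u}$ and $R_{u}$ for $G_{\mathbf{s}}$ and $R(\mathbf{s})$ when
$\mathbf{s}=(a_{u1},\ldots,a_{un})$. The edges of $G_{u}$ are the pairs forming
an odd triple with $u$, and the neighborhood of $v$ in $G_{u}$ is $A_{uv}$.
Setting $f_{u}=d(u)-n/2$, we get from (\ref{Rs})
\begin{equation}
R_{u}=D_{u}+F_{u},\quad\text{where}\quad
F_{u}=f_{u}^{2}+e(G)-n^{2}/4\geq f_{u}^{2}-\theta\geq0. \label{Ru}
\end{equation}
So, up to the term $F_{u}$, the first derivatives of $L$ are values of the form
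$R$. We measure their distance from the bound $xz$ by
\[
\sigma_{u}=R_{u}-xz\geq0.
\]

For an edge $uv$, the number of vertices joined to both ends exceeds the number
joined to neither by $d(u)+d(v)-n$. Summing over all edges, we find that
\[
3k_{3}(G)-(N-k_{3}(G))=\sum_{u}d(u)^{2}-ne(G)=\sum_{u}F_{u}.
\]
Therefore,
\begin{equation}
4k_{3}(G)=N+\sum_{u}F_{u}\qquad\text{and}\qquad
\sum_{u}\sigma_{u}=3N+\sum_{u}F_{u}-nxz. \label{count}
\end{equation}

Finally, $a_{ut}a_{vt}=-a_{uv}$ exactly when $t\in A_{uv}$, so $G_{v}$ is
obtained by switching $G_{u}$ at $A_{uv}$. If $c_{uv}$ is the number of common
edges of $G_{u}$ and $G_{v}$, it follows that
\begin{equation}
D_{u}+D_{v}=D_{uv}(n-D_{uv})+2c_{uv}. \label{pair}
\end{equation}

The next claim is the perturbation step.

\begin{claim}
\label{cl1}Let $u\in[n]$ and $X\subset[n]$. Write $i_{v}$ for the number of
neighbors of $v$ in $X$ in the graph $G_{u}$. Then
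\[
\sigma_{u}\geq\sum_{v\in X}(2D_{uv}-n-2i_{v})-2|f_{u}||X|.
\]
\end{claim}

\begin{proof}
Change the signs of $(a_{u1},\ldots,a_{un})$ on $X$. This switches $G_{u}$ at
$X$, so the first term on the right of (\ref{Rs}) increases by
\[
|X|(n-|X|)-2\sum_{v\in X}(D_{uv}-i_{v})
=-|X|^{2}-\sum_{v\in X}(2D_{uv}-n-2i_{v}).
\]
The second term increases by at most $2|f_{u}||X|+|X|^{2}$. Since the new value
of $R$ is at least $xz$, the claim follows.
\end{proof}

\subsection*{Proof that $4k_{3}(G)\geq x^{2}z$}

If $p=0$, then (\ref{count}) gives
\begin{equation}
12k_{3}(G)=nxz+\sum_{u}\sigma_{u}+2\sum_{u}F_{u}\geq3x^{2}z, \label{p0}
\end{equation}
and we are done. So let $p>0$, and set
\[
y_{u}=\min\left(1,\frac{\sigma_{u}}{xp}\right),\qquad C=\frac{x+z}{p}.
\]
In $S_{b,n}$ the vector $(y_{u})$ is the indicator of $U_{3}\cup W_{3}$, a set
meeting every odd triple exactly once. In general it is nearly a fractional
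cover of the odd triples. To describe the exceptions, call a pair $uv$
\emph{deficient} if
\[
D_{uv}>x+z\qquad\text{and}\qquad\delta_{uv}:=1-y_{u}-y_{v}>0.
\]
The argument has four steps:

- every uncovered odd triple contains a deficient pair (Claim \ref{cl2});

- the total defect can be charged to the ends of such pairs (Claim \ref{cl3});

- each deficient pair at $u$ offers a way to decrease $R_{u}$ (Claim \ref{cl4});

- hence $\sigma_{u}+CF_{u}$ exceeds the charge of $u$ (Claim \ref{cl5}).

\begin{claim}
\label{cl2}If $\{u,v,w\}$ is odd and $y_{u}+y_{v}+y_{w}<1$, then it contains a
deficient pair.
\end{claim}

\begin{proof}
Let $D_{uv}$ be the largest of $D_{uv}$, $D_{vw}$, $D_{wu}$, and assume that
$D_{uv}\leq x+z$. It is enough to show that
$\sigma_{u}+\sigma_{v}+\sigma_{w}\geq xp$.

If $D_{uv}\geq x$, then (\ref{Ru}) and (\ref{pair}) give
$\sigma_{u}+\sigma_{v}\geq x(x+z)-2xz=xp$.

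Otherwise, by (\ref{sum}), the three numbers lie in $[z,x]$ and sum to at least
$n$. The function $t(n-t)$ is increasing and concave on $[z,x]$, so the sum of
its values at these numbers is at least the sum of its values at $x,x,z$.
Adding the three instances of (\ref{pair}), we get
$R_{u}+R_{v}+R_{w}\geq x^{2}+2xz=xp+3xz$.
\end{proof}

Let $B_{u}$ be the set of all $v$ such that $uv$ is deficient. For $v\in B_{u}$
set
\[
i_{uv}=|A_{uv}\cap B_{u}|,\qquad m_{uv}=D_{uv}-i_{uv}/2,
\]
and define
\[
Q_{u}=\sum_{v\in B_{u}}\frac{\delta_{uv}}{1+\delta_{uv}}\,m_{uv}.
\]

\begin{claim}
\label{cl3}The sum $\Delta$ of $\max(0,1-y_{u}-y_{v}-y_{w})$ over all odd
triples $\{u,v,w\}$ satisfies $\Delta\leq\sum_{u}(1-y_{u})Q_{u}$.
\end{claim}

\begin{proof}
By Claim \ref{cl2}, we can divide each positive term of $\Delta$ equally among
the deficient pairs of its triple. A deficient pair $uv$ lies in $D_{uv}$ odd
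triples, each of which contributes at most $\delta_{uv}$ to $\Delta$. At least
$i_{uv}$ of them contain another deficient pair. Hence $uv$ receives at most
$\delta_{uv}m_{uv}$ and, by symmetry, at most $\delta_{uv}m_{vu}$. Now pass the
fraction $(1-y_{u})/(1+\delta_{uv})$ of this amount to $u$, and the remaining
fraction $(1-y_{v})/(1+\delta_{uv})$ to $v$.
\end{proof}

\begin{claim}
\label{cl4}Let $v\in B_{u}$, and set $\delta=\delta_{uv}$, $h=2D_{uv}-n$,
$g=h-2i_{uv}$. Then $\delta,h,g$ satisfy the hypotheses of Lemma \ref{le1}.
Moreover, $m_{uv}=(2n+h+g)/4\geq x+z$.
\end{claim}

\begin{proof}
Note that $z<h\leq n$. As $y_{u}$ and $y_{v}$ are less than $1$, we have
\[
R_{u}+R_{v}=2xz+(1-\delta)xp=(n^{2}-z^{2})/4-\delta xp.
\]
Comparing this with (\ref{Ru}) and (\ref{pair}), we obtain
\begin{equation}
h^{2}=h_{0}^{2}+8c_{uv}+4F_{u}+4F_{v},\quad\text{where}\quad
h_{0}^{2}=z^{2}+4\delta xp. \label{hh}
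\end{equation}
Thus $h\geq h_{0}$. Since $z^{2}\geq4\theta$, we also get $h>2|f_{u}|$. Now
Claim \ref{cl1} with $X=\{v\}$ gives $\sigma_{u}>0$, and so $\delta<1$.

Every edge of $G_{u}$ inside $A_{uv}$ is an edge of $G_{v}$ as well. Each vertex
of $A_{uv}\cap B_{u}$ has degree greater than $x+z$ in $G_{u}$, so it has more
than
\[
x+z-(n-D_{uv})=(h+z)/2
\]
neighbors in $A_{uv}$. Counting the edges at $k$ such vertices, we find that
$c_{uv}\geq k(h+z)/2-\binom{k}{2}$. Hence, by (\ref{hh}),
\[
h^{2}-h_{0}^{2}\geq4k(h+z+1-k)\quad\text{for }k=0,1,\ldots,i_{uv}.
\]
For $k=\lceil(h+z)/2\rceil$ the right side exceeds $h^{2}$. Therefore
$i_{uv}<(h+z)/2$, that is, $g+z>0$. Taking $k=i_{uv}$, we get
\[
(g+z)^{2}=(h+z)^{2}-4i_{uv}(h+z-i_{uv})\geq2zh+z^{2}+h_{0}^{2},
\]
as required. In particular, $g\geq h_{0}>z$, and so
$m_{uv}=(2n+h+g)/4\geq(n+z)/2=x+z$.
\end{proof}

\begin{claim}
\label{cl5}If $B_{u}\neq\varnothing$, then $Q_{u}<\sigma_{u}+CF_{u}$.
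\end{claim}

\begin{proof}
Suppose that $\sigma_{u}+CF_{u}\leq Q_{u}$, and set $Y=|B_{u}|$. For
$v\in B_{u}$ let $\rho_{v}$ be the number $\rho$ of Lemma \ref{le1} for the
values given in Claim \ref{cl4}. Claim \ref{cl1} with $X=B_{u}$ says that
$\sigma_{u}\geq Q_{u}+\sum_{v\in B_{u}}\rho_{v}-2|f_{u}|Y$. Hence
\begin{equation}
\sum_{v\in B_{u}}\rho_{v}\leq2|f_{u}|Y-CF_{u}. \label{rho}
\end{equation}
Next, $\sum_{v\in B_{u}}m_{uv}$ is the number of edges of $G_{u}$ that meet
$B_{u}$, so it is at most $D_{u}\leq xz+\sigma_{u}\leq xz+Q_{u}$. Subtracting
$Q_{u}$ and using $m_{uv}\geq x+z$, we obtain
\begin{equation}
\sum_{v\in B_{u}}\frac{1}{1+\delta_{uv}}\leq\frac{xz}{x+z}. \label{size}
\end{equation}

Let first $z\leq n/8$. Lemma \ref{le1}, the Cauchy--Schwarz inequality, and
(\ref{size}) give
\[
\sum_{v\in B_{u}}\rho_{v}>z\sum_{v\in B_{u}}(1+\delta_{uv})
\geq\frac{x+z}{x}Y^{2}>Y^{2}.
\]
On the other hand, $(|f_{u}|-Y)^{2}\geq\theta$ since $Y$ is an integer. As
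$C\geq1$, the right side of (\ref{rho}) is at most
$2|f_{u}|Y-f_{u}^{2}+\theta\leq Y^{2}$, a contradiction.

Let now $z>n/8$ and $\mu=\min(z,p)$. By Lemma \ref{le1}, the left side of
(\ref{rho}) exceeds $\mu Y$. If $|f_{u}|\leq1/2$, then $2|f_{u}|\leq\mu$,
because $f_{u}=0$ for even $n$ and $\mu\geq1$ for odd $n$; this contradicts
(\ref{rho}). If $|f_{u}|>1/2$, then
$F_{u}\geq f_{u}^{2}-\theta\geq\frac{8}{9}f_{u}^{2}$. Since (\ref{size}) gives
$Y\leq2xz/(x+z)$, we see that
\[
2|f_{u}|Y-CF_{u}\leq\frac{9Y^{2}}{8C}\leq\frac{9xzp}{4(x+z)^{2}}\,Y.
\]
Clearly $9xz\leq4(x+z)^{2}$. Also $z>2x/7$, and so
\[
9xp\leq\frac{45}{7}x^{2}<\frac{324}{49}x^{2}\leq4(x+z)^{2}.
\]
Thus the right side of (\ref{rho}) is at most $\mu Y$, again a contradiction.
\end{proof}

Since $Q_{u}=0$ when $B_{u}$ is empty, Claim \ref{cl5} implies that
\begin{equation}
(1-y_{u})Q_{u}\leq(1-y_{u})\sigma_{u}+CF_{u}\quad\text{for every }u.
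\label{last1}
\end{equation}
Furthermore,
\begin{equation}
y_{u}D_{u}\leq y_{u}(xz+\sigma_{u})\leq\frac{x}{p}\sigma_{u}-(1-y_{u})\sigma_{u}.
\label{last2}
\end{equation}
Indeed, the second inequality is an identity for $\sigma_{u}\leq xp$, and is
strict for $\sigma_{u}>xp$. Summing $y_{u}+y_{v}+y_{w}$ over all odd triples,
and then applying Claim \ref{cl3}, (\ref{last1}) and (\ref{last2}), we get
\begin{equation}
N\leq\sum_{u}y_{u}D_{u}+\Delta\leq\frac{x}{p}\sum_{u}\sigma_{u}
+\frac{x+z}{p}\sum_{u}F_{u}. \label{last3}
\end{equation}
Multiply by $p$ and substitute the second identity in (\ref{count}). As
$3x-p=2x+z=n$, the result is
\[
nx^{2}z\leq nN+n\sum_{u}F_{u}=4nk_{3}(G),
\]
which is the desired inequality.

\subsection*{The case of equality}

Suppose that $b$ is an integer and $4k_{3}(G)=x^{2}z$.

\begin{claim}
\label{cl6}All $F_{u}$ are zero, and some $G_{u}$ consists of a complete
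bipartite graph $K_{x,z}$ and $x$ isolated vertices.
\end{claim}

\begin{proof}
Let $p>0$. Equality holds in (\ref{last1}), (\ref{last2}) and (\ref{last3}).
If $y_{u}=1$, this gives $F_{u}=0$ and $\sigma_{u}=xp$. If $y_{u}<1$, then
(\ref{last1}) and Claim \ref{cl5} give $B_{u}=\varnothing$, and so
$F_{u}=\sigma_{u}=0$. Hence $\Delta=0$, and every odd triple has exactly one
vertex in the set $Z=\{v:y_{v}=1\}$. As $N=x^{2}z$ and $D_{v}=x^{2}$ for
$v\in Z$, we have $|Z|=z$.

Take $u\notin Z$. Every edge of $G_{u}$ has exactly one end in $Z$. For
$v,v^{\prime}\in Z$, the neighborhood of $v^{\prime}$ in $G_{v}$ is empty, and
it equals the symmetric difference of $A_{uv}$ and $A_{uv^{\prime}}$. So all
vertices of $Z$ have the same neighborhood in $G_{u}$. Its size is $x$, since
$D_{u}=xz$.

Let $p=0$. Then $n$ is even, and (\ref{p0}) shows that
$F_{u}=f_{u}=\sigma_{u}=0$ for all $u$. Thus $D_{u}=x^{2}$, and Claim \ref{cl1}
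gives $D_{uv}\leq n/2$. By (\ref{pair}) we have $D_{uv}(n-D_{uv})\leq2x^{2}$,
so $D_{uv}\leq x$ for all pairs. Take an odd triple $\{u,v,w\}$. By
(\ref{sum}), the sets $A_{uv}$, $A_{vw}$, $A_{wu}$ have size $x$ and partition
$[n]$. Now (\ref{pair}) gives $c_{uv}=c_{uw}=0$, so every edge of $G_{u}$ has
exactly one end in $A_{uv}$ and exactly one in $A_{uw}$. As $D_{u}=x^{2}$, the
claim follows.
\end{proof}

By Claim \ref{cl6}, $G$ is a switching of a complete tripartite graph with
classes of sizes $x,x,z$. Hence its vertices split into sets $U_{i}$, $W_{i}$,
joined as in the definition of $S_{b,n}$, where the sums $|U_{i}|+|W_{i}|$ are
$2b$, $2b$, $n-4b$. Set $\varepsilon_{i}=(|U_{i}|-|W_{i}|)/2$. If
$\{i,j,k\}=\{1,2,3\}$ and $u\in U_{i}\cup W_{i}$, then
\[
|\varepsilon_{j}+\varepsilon_{k}-\varepsilon_{i}|=|f_{u}|\leq1/2,
\]
because $F_{u}=0$. Adding two of these inequalities gives
$|\varepsilon_{k}|\leq1/2$ for every $k$. Since $\varepsilon_{1}$ and
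$\varepsilon_{2}$ are integers, they vanish, and $G=S_{b,n}$. Theorem
\ref{mainTh} is proved.\hfill$\Box$

\section{\label{app}Extremal graphs and applications}

\subsection{Proof of Theorem \ref{thCFS}}

Set $z=n-4b$. The graph $S_{b,n}$ has
$4b^{2}+2bz+\lfloor z^{2}/4\rfloor=\lfloor n^{2}/4\rfloor$ edges and $b^{2}z$
triangles. Its booksize is $b$, as $z\leq2b$. So it attains the bound.

Let $G$ be as in the theorem. It is not bipartite, and so $\tau=\tau(G)>0$.
Being an integer, $b$ satisfies the hypotheses of Theorem \ref{mainTh}. Hence
it is enough to prove that $\tau\geq b(n-4b)$.

Suppose not. The function $t(n-4t)$ decreases to $0$ on $[b,n/4]$, so
$\tau=t(n-4t)$ for some $t\in(b,n/4)$.

If $n$ is odd, we need to know that $t\leq(n-1)/4$. Take a partition with
$\tau$ edges inside its classes, and let the classes have sizes
$n/2\pm\gamma$, where $\gamma>0$. At most $\tau-\gamma^{2}+1/4$ edges are
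missing between the classes. Counting the triangles on an edge inside a class,
we find that
\[
b\geq n/2-\gamma-(\tau-\gamma^{2}+1/4)\geq(n-1)/2-\tau.
\]
Thus $\tau\geq(n-1)/4$, which means that $t\leq(n-1)/4$.

So Theorem \ref{mainTh} applies with $t$ in place of $b$, and gives
$k_{3}(G)\geq t\tau>b\tau$. This contradicts (\ref{book}).\hfill$\Box$

\subsection{Proof of Theorem \ref{thCof}}

We use the standard double cover of a switching class. Let $A=(a_{uv})$ be the
$\pm1$ matrix of $H$, defined as in Section 2. Define $G$ on
$[n]\times\{-1,1\}$ by joining $(u,i)$ to $(v,j)$ whenever $ij\,a_{uv}=-1$.
Then $G$ is an $n$-regular graph of order $2n$. Each odd triple of $H$ gives
two triangles of $G$, and there are no others, so $k_{3}(G)=2N(H)$.

Given a sign vector $\mathbf{s}$ on the vertices of $G$, set
$t_{u}=(s_{(u,1)}-s_{(u,-1)})/2$. Then
\[
R(\mathbf{s})=n^{2}+\gamma(\mathbf{s})^{2}-\mathbf{t}^{T}A\mathbf{t}.
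\]
The form $\mathbf{t}^{T}A\mathbf{t}$ is convex in each variable, so its maximum
on $[-1,1]^{n}$ is attained at a sign vector $\mathbf{r}$. There it equals
$n^{2}-4e(H_{\mathbf{r}})$, which is at most $n^{2}-4e(H)$ because $H$ is
minimal. Hence
\[
\tau(G)\geq2e(H)\geq x(2n-4x).
\]
Theorem \ref{mainTh}, applied to $G$ with $b=x$, gives
$2N(H)\geq x^{2}(2n-4x)$, proving the first assertion.

For an integer $x$ with $n/3\leq x<n/2$, let $z=n-2x$, and let $H$ be $K_{x,z}$
together with $x$ isolated vertices; this is the example of \cite{MaWa14}. It
has $x^{2}z$ odd triples, and every pair lies in at most $x$ of them. In any
switching of $H$ each of these triples contains an edge, so every switching has
at least $xz$ edges. Thus $H$ is minimal and attains the bound.

Letting $x/n\rightarrow\xi$, we conclude that
$\varphi_{2}(2\xi(1-2\xi))=6\xi^{2}(1-2\xi)$ for $1/3\leq\xi\leq1/2$. The
formula for $\varphi_{2}(\alpha)$ follows on taking
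$\xi=(1+\sqrt{1-4\alpha})/4$.\hfill$\Box$

\end{document}
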